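# The inverse Galois problem for first-order theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which topological groups are Lascar Galois groups. They are exactly the quotients of compact groups by compactly generated normal subgroups. For countable theories they are exactly the quotients of compact Polish groups by $F_\sigma$ normal subgroups, which is the converse of a theorem of Krupiński and Rzepecki. When the compact group is profinite, the theory can be taken dp-minimal. The same quotients occur as $\Gamma/\Gamma^{000}$ for definable groups $\Gamma$. We also determine the Borel cardinalities of Lascar groups, and we disprove the Krupiński–Pillay–Solecki conjecture on the Borel cardinalities of Lascar strong types.

## 1. Introduction

Lascar [La] attached to each complete theory $T$ a quasi-compact topological group $\mathrm{Gal}(T)$. It need not be Hausdorff, and the closure of its identity is denoted $\mathrm{Gal}_0(T)$. Below, "compact" includes Hausdorff. A subgroup is *compactly generated* if it is generated, as an abstract group, by a compact set.

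### Previous results

Every compact group is a Lascar group (see [Zi]; the Lie case is due to Bouscaren, Lascar and Pillay). The first non-Hausdorff example is due to Casanovas, Lascar, Pillay and Ziegler [CLPZ]. Further examples come from covers of the circle and central extensions [CP, GK, KPS]. In the examples computed in these papers, $\mathrm{Gal}_0(T)$, or its analogue $\Gamma^{00}/\Gamma^{000}$, is abelian.

In the other direction, Krupiński, Pillay and Rzepecki [KPR] showed that $\mathrm{Gal}(T)$ is a quotient of a compact group. Hrushovski [Hr] obtained it from a canonical compact group by factoring out the subgroup generated by a compact normal set. For countable $T$, Krupiński and Rzepecki [KR] showed that $\mathrm{Gal}(T)\cong G/H$ with $G$ compact Polish and $H$ normal and $F_\sigma$. Under NIP they showed that this presentation also computes Borel cardinalities, and they asked whether NIP is needed [KR, Question 7.15].

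On a Kim–Pillay class, Lascar equivalence $\equiv_L$ is trivial or non-smooth [KMS]. Krupiński, Pillay and Solecki realized the Borel cardinalities $E_0$ and $\ell^\infty$. They conjectured that every non-smooth $K_\sigma$ equivalence relation occurs [KPS, Conjecture 2]. Whether any third non-smooth value occurs is listed as open in [KR, §7.4].

### New results

**Theorem A.**

1. A topological group is the Lascar group of a complete first-order theory if and only if it is isomorphic to $G/H$, with $G$ compact and $H$ a compactly generated normal subgroup. The theory can be taken of cardinality at most $\mathrm{weight}(G)+\aleph_0$.
2. The Lascar groups of countable theories are exactly the groups $G/H$ with $G$ compact Polish and $H$ an $F_\sigma$ normal subgroup.
3. In both statements, if $G$ is profinite, the theory can be taken one-sorted and dp-minimal, hence NIP.

**Theorem B.** For $G,H$ as in A(1), there is a $\emptyset$-definable group $\Gamma$, in a theory of cardinality at most $\mathrm{weight}(G)+\aleph_0$, such that $\Gamma/\Gamma^{000}_\emptyset\cong G/H$ as topological groups.

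With [KR, Corollary 8.5], this shows that the groups $\Gamma/\Gamma^{000}_\emptyset$ in countable theories are also exactly those of A(2). For example, the nontrivial perfect group $\prod_{\mathbb N}A_5/\bigoplus_{\mathbb N}A_5$ is $\mathrm{Gal}_0(T)$ for a dp-minimal $T$. It is also $\Gamma^{00}_\emptyset/\Gamma^{000}_\emptyset$ for some definable group $\Gamma$.

**Theorem C.** Consider countable theories.

1. The NIP hypothesis can be removed from the main theorem of [KR]. That is, let $r\colon G\to\mathrm{Gal}(T)$ be the compact Polish cover constructed there. Let $E$ be a bounded invariant equivalence relation on the realizations of $\mathrm{tp}(a)$, with $a$ a countable tuple, and let $L=\{g: r(g)\text{ fixes }[a]_E\}$. Then $E\sim_B G/L$.
2. The Borel cardinalities of the groups $\mathrm{Gal}(T)$ are exactly those of the quotients $G/H$ in A(2). The Borel cardinalities of the groups $\mathrm{Gal}_0(T)$ are exactly those of such quotients with $H$ dense.
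3. Every such quotient with $H$ dense is Borel bireducible with $\equiv_L$ on a Kim–Pillay class of single elements. If $G$ is profinite, the theory can be taken dp-minimal.

An $F_\sigma$ ideal on $\mathbb N$ containing the finite sets is a dense subgroup of $(\mathbb Z/2)^{\mathbb N}$. So $E_1$ and the summable-ideal relation $E_2$ occur in dp-minimal theories. By Mazur's embedding of $([\mathbb N]^{\infty},\subseteq^*)$ into the $F_\sigma$ ideals under Borel reducibility [Maz], so do continuum many pairwise incomparable Borel cardinalities. Nevertheless, the conjecture of [KPS] fails.

**Theorem D.** Let $T$ be countable, and let $Y$ be a Kim–Pillay class or the set of realizations of a complete type over $\emptyset$, in countably many variables. If $\equiv_L$ on $Y$ is Borel reducible to a countable Borel equivalence relation, then it is Borel reducible to $E_0$.

The orbit relation $E_\infty$ of the shift action of $F_2$ on $2^{F_2}$ is countable, $K_\sigma$, and not reducible to $E_0$ [DJK]. It is therefore a counterexample to [KPS, Conjecture 2].

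### Method

We label pairs of leaves of a generic trivalent tree by group elements, allowing holonomy only at branch points. The automorphisms that fix a leaf then generate exactly the prescribed normal subgroup. This suffices for profinite $G$. For general $G$ the labels must lie in a definable group, which could contribute unwanted Lascar types. We prevent this by using a free group with a Baire-generic homomorphism to $G$.

The unlabelled trees are Cameron's [Ca]. The labelling was suggested by Rolli's quasimorphisms [Ro]. The generic theory is a topological form of Robinson's finite forcing.

## 2. Preliminaries

We work in a monster model $\mathfrak C$. An automorphism is *Lascar strong* if it is a product of automorphisms that each fix some model pointwise. The group $\mathrm{Gal}(T)$ is the quotient of $\mathrm{Aut}(\mathfrak C)$ by the Lascar strong automorphisms, and $[\sigma]$ is the class of $\sigma$. We use the following standard facts [CLPZ, Zi, KPS].

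* Join two tuples when they begin an infinite indiscernible sequence, and let $d_L$ be the resulting graph distance. Then $a\equiv_L b$ means $d_L(a,b)<\infty$. The condition $d_L\le n$ is type-definable and can be checked on finite subtuples.
* If $a\equiv_M b$ for a model $M$, then $d_L(a,b)\le2$. If $a,b$ begin an $A$-indiscernible sequence, then $a\equiv_M b$ for some model $M\supseteq A$.
* A symmetric formula $\theta(y,y')$ over $\emptyset$ is *thick* if, for some $n$, among any $y_1,\dots,y_n$ there are $i<j$ with $\theta(y_i,y_j)$. Thick formulas are closed under conjunction, and together they define $d_L\le1$.
* Let $m$ enumerate a model $M$, and let $S_m(M)$ be the space of extensions of $\mathrm{tp}(m)$ to $M$. The map $p=\mathrm{tp}(\sigma m/M)\mapsto[p]:=[\sigma]$ is a topological quotient map onto $\mathrm{Gal}(T)$. Its fibres are the Lascar classes.
* The Kim–Pillay classes are the orbits of the preimage of $\mathrm{Gal}_0(T)$ in $\mathrm{Aut}(\mathfrak C)$.

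Borel cardinalities are computed on type spaces over any countable model. That of $G/L$ is that of the left coset relation on $G$. We write $\sim_B$ for Borel bireducibility. A continuous surjection between compact spaces is a quotient map, and it has a Borel section if the spaces are Polish. Standard descriptive set theory is taken from [Ke2].

A *defect set* in a group is a subset that contains $1$ and is closed under inversion and conjugation. A compactly generated normal subgroup of a compact group is generated by a compact defect set.

**Lemma 2.1** (cf. [FS]). An $F_\sigma$ subgroup $H$ of a compact Polish group $G$ is compactly generated.

*Proof.* Write $H=\bigcup_n K_n$ with $K_n$ compact. Let $G=U_0\supseteq U_1\supseteq\cdots$ be a base of closed neighbourhoods of $1$. By total boundedness, there are finite $P_n\subseteq H\cap U_n$ with $H\cap U_n\subseteq P_nU_{n+1}$. By induction, $H\subseteq P_0\cdots P_{n-1}U_n$.

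Put $C_n=U_n\cap(P_0\cdots P_{n-1})^{-1}K_n$. This is a compact subset of $H$, and $K_n\subseteq P_0\cdots P_{n-1}C_n$. So $\{1\}\cup\bigcup_n(P_n\cup C_n)$ generates $H$. It is compact because $P_n\cup C_n\subseteq U_n$. ∎

## 3. Trees with holonomy

A *tree on* a finite set $A$ is a finite tree whose leaves are the elements of $A$ and whose other vertices have degree three. We allow the trivial cases $|A|\le1$. For distinct leaves, write $ab|cd$ if the path from $a$ to $b$ is disjoint from the path from $c$ to $d$. This *quartet relation* determines the tree. Its restriction to a subset comes from a tree on that subset.

Deleting an edge partitions $A$ into two nonempty sets. Such a partition is a *split*, written $A_1|A_2$. If $|A|\ge2$, there are $2|A|-3$ edges, and every extension to $A\cup\{b\}$ arises by subdividing an edge and attaching $b$ there.

Fix a group $\Lambda$ and a defect set $S\subseteq\Lambda$.

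**Definition 3.1.** A *$(\Lambda,S)$-tree* is a set $X$ with a quaternary relation that comes from a tree on each finite subset, and with a function $f\colon X^2\to\Lambda$ such that:

* (T1) $f(a,a)=1$ and $f(b,a)=f(a,b)^{-1}$;
* (T2) $f(a,b)f(b,c)f(c,a)\in S$;
* (T3) if $ab|cd$, then $f(a,c)f(c,b)f(b,d)f(d,a)=1$.

We call the products in (T2) and (T3) *holonomies*. These conditions do not depend on the starting point or the direction of the cycle. Isomorphisms and embeddings preserve the quartet relation and the values of $f$.

**Lemma 3.2 (joins).** Let $A_1,A_2$ be disjoint finite sets, with $a_i\in A_i$. Suppose that $A_1\cup\{a_2\}$ and $A_2\cup\{a_1\}$ carry $(\Lambda,S)$-tree structures with the same value of $f(a_1,a_2)$.

(a) They have a unique common extension to a $(\Lambda,S)$-tree on $A_1\cup A_2$ in which $A_1|A_2$ is a split. We call it their *join*.

(b) If $g$ is an isomorphism between subsets of $A_1\cup\{a_2\}$ with $g(a_2)=a_2$, then $g\cup\mathrm{id}_{A_2}$ is an isomorphism between subsets of the join.

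*Proof.* The underlying tree is forced. Remove the leaf $a_2$ from the first tree and the leaf $a_1$ from the second, and fuse the two loose edges. A quartet with points $x,x'\in A_1$ and $y,y'\in A_2$ is $xx'|yy'$. In a quartet with exactly one point in $A_i$, that point can be replaced by $a_i$.

Conditions (T1) and (T3) force

$$f(x,y)=f(x,a_2)\,f(a_2,a_1)\,f(a_1,y)\qquad(x\in A_1,\ y\in A_2).\tag{1}$$

Define $f$ by (1) and (T1). This agrees with the given values when $x=a_1$ or $y=a_2$. For $x,x'\in A_1$ and $y\in A_2$ we get

$$f(x,y)f(y,x')=f(x,a_2)f(a_2,x').\tag{2}$$

The same holds with the two sides exchanged. So in a triangle or quartet with exactly one point in $A_i$, replacing that point by $a_i$ preserves the holonomy up to conjugacy. Conditions (T2) and (T3) follow in these cases. For a quartet $xx'|yy'$, condition (T3) holds because the right side of (2) does not depend on $y$. This proves (a).

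In (b) we have $f(gx,a_2)=f(x,a_2)$, so $f(gx,y)=f(x,y)$ by (1). Quartets are preserved by their description above. ∎

**Lemma 3.3.** Finite $(\Lambda,S)$-trees have disjoint amalgamation.

*Proof.* By induction it suffices to amalgamate $B=A\cup\{b\}$ and $C=A\cup\{c\}$ over $A$. If $A=\emptyset$, put $f(b,c)=1$. If $A=\{a\}$, put $f(b,c)=f(b,a)f(a,c)$.

Otherwise, attach $b$ and $c$ to their respective edges of the tree on $A$, at distinct subdivision points. Cutting between these points gives a partition of $A$ into nonempty sets $A_1,A_2$. Here $(A_1\cup\{b\})|A_2$ is a split of $B$, and $A_1|(A_2\cup\{c\})$ is a split of $C$. Choose $a_i\in A_i$, and join $A_1\cup\{b,a_2\}\subseteq B$ with $A_2\cup\{c,a_1\}\subseteq C$. By uniqueness of joins, the result extends both $B$ and $C$. ∎

Let a group $\Gamma$ act by automorphisms on a $(\Lambda,S)$-tree $X$. Call $(X,\Gamma)$ *rich* if every finite $(\Lambda,S)$-tree embeds in $X$, and every isomorphism between finite subsets of $X$ is induced by an element of $\Gamma$. Then $\Gamma$ is transitive, and every finite extension of a finite $A\subseteq X$ embeds in $X$ over $A$.

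Richness is a first-order scheme about the three-sorted structure $(\Lambda,X,\Gamma)$. If $\Lambda$ is countable, Lemma 3.3 gives a Fraïssé limit $X(\Lambda,S)$, which is rich with its full automorphism group.

**Lemma 3.4.** Let $(X,\Gamma)$ be rich.

(a) For $o\in X$, the map $g\mapsto f(o,go)\langle S\rangle$ is an epimorphism $\Gamma\to\Lambda/\langle S\rangle$. Its kernel is generated by the elements that have a fixed point. Changing $o$ conjugates this epimorphism.

(b) If $g\in\Gamma$ has a fixed point and $A,B\subseteq X$ are finite, there are $h,k\in\Gamma$ such that $h$ agrees with $g$ on $A$ and fixes $kB$ pointwise.

*Proof.* (a) Modulo $\langle S\rangle$ we have $f(x,y)f(y,z)=f(x,z)$. Since $f$ is $\Gamma$-invariant, the map is a homomorphism, and changing $o$ conjugates it. Taking $o$ to be a fixed point of $g$ shows that such a $g$ lies in the kernel. Surjectivity follows from richness.

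Suppose that $go\neq o$ and $f(o,go)=s_1\cdots s_n$, with $n\ge1$ and $s_i\in S$. Take any tree on points $y_0,\dots,y_n$, and set $f(y_i,y_j)=s_{i+1}\cdots s_j$ for $i<j$. All holonomies are trivial. So this tree embeds in $X$ with $y_0=o$ and $y_n=go$.

Since $s_i\in S$, there is a further point $z_i$ with $f(z_i,y_{i-1})=f(z_i,y_i)=1$. Some $g_i\in\Gamma$ fixes $z_i$ and sends $y_{i-1}$ to $y_i$. Then $(g_n\cdots g_1)^{-1}g$ fixes $o$.

(b) Let $go=o$. We may assume that $o\in A$, $|A|\ge2$ and $B\ne\emptyset$. Put $D=A\cup gA$ and choose $d\in D\setminus\{o\}$. Take an abstract copy $B'$ of $B$ with $B'\cap D=\{o\}$. Amalgamate $B'$ with $\{o,d\}$ over $\{o\}$, and join the result with $D$ along the split $(D\setminus\{o\})|B'$.

Embed this join in $X$ over $D$. Then $B'=kB$ for some $k\in\Gamma$. By Lemma 3.2(b), $g|_A\cup\mathrm{id}_{B'}$ is an isomorphism, so it is induced by some $h\in\Gamma$. ∎

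The next lemma is needed only for Theorem B. It uses the classical infinite-repetition trick for commutators. We write $[h,t]=hth^{-1}t^{-1}$.

**Lemma 3.5.** Let $\Lambda$ be countable and $X=X(\Lambda,S)$. Every automorphism of $X$ with a fixed point is a product of six automorphisms $k$ with the following property: there is $t\in\mathrm{Aut}(X)$ such that, for every $n\geq1$, $k=[h,t^n]$ for some $h\in\mathrm{Aut}(X)$.

*Proof.* By Lemma 3.4(b), such an automorphism is a product of two automorphisms that each fix three distinct points. So let $g$ fix distinct points $a,b,c$.

Put $Y(a;b,c)=\{a\}\cup\{x:ax|bc\}$. This is the branch containing $a$ at the branch point of $a,b,c$. The three branches partition $X$, and $g$ preserves each of them. By Lemma 3.2(b), the map equal to $g$ on one branch and to the identity elsewhere is an automorphism. It therefore suffices to prove the property for an automorphism $k$ supported in $Y=Y(a;b,c)$.

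Amalgamate $\{a,b,c\}$ with a copy $\{a',b,c\}$ as in Lemma 3.3, so that $ba|a'c$, and realize $a'$ in $X$. Let $t$ fix $b,c$ and send $a$ to $a'$. The points $t^ia$ branch off the path from $b$ to $c$ at distinct places, in the order of $i$. Hence the sets $t^iY=Y(t^ia;b,c)$ are pairwise disjoint.

The product $h=\prod_{j\ge0}t^{nj}kt^{-nj}$ is thus a well-defined permutation. It is an automorphism, since on each finite set it agrees with a finite subproduct. Finally, $[h,t^n]=k$. ∎

## 4. Recognizing the Lascar group, and the profinite case

In Sections 4–6, $G$ is a compact group, $K\subseteq G$ is a compact defect set, and $H=\langle K\rangle$.

**Lemma 4.1.** Suppose that $\mathrm{Aut}(\mathfrak C)$ is transitive on a sort $X$. Let $F\colon X^2\to G$ be a surjection satisfying (T1) and (T2) for $K$, such that preimages of closed sets are $\emptyset$-type-definable. Fix $o\in X$, and assume:

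$$\text{every }\sigma\in\mathrm{Aut}(\mathfrak C)\text{ with }F(o,\sigma o)\in H\text{ is Lascar strong.}\tag{3}$$

Then $\mathrm{Gal}(T)\cong G/H$ as topological groups.

If moreover $T$ is countable and $G$ is Polish, then $\mathrm{Gal}(T)\sim_B G/H$. In that case, both $\mathrm{Gal}_0(T)$ and $\equiv_L$ on the Kim–Pillay class of $o$ are Borel bireducible with $\overline H/H$.

*Proof.* The function $F$ is invariant, so $\chi(\sigma)=F(o,\sigma o)H$ is an epimorphism, as in Lemma 3.4(a). It kills every automorphism fixing a point of $X$, and hence every Lascar strong automorphism. By (3), it induces a group isomorphism $\mathrm{Gal}(T)\to G/H$.

Let $m$ enumerate a model $M\ni o$. The isomorphism is induced by the continuous surjection

$$S_m(M)\to G,\qquad \mathrm{tp}(\sigma m/M)\mapsto F(o,\sigma o).$$

So it is a homeomorphism, and it sends $\mathrm{Gal}_0(T)$ to $\overline H/H$. In the countable case, this surjection and a Borel section give the assertions about the two Galois groups.

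For $x,y\in X$, the isomorphism shows that $x\equiv_Ly$ if and only if $F(o,x)H=F(o,y)H$. It also shows that the Kim–Pillay class of $o$ is $\{x:F(o,x)\in\overline H\}$. Now use the continuous surjection $\mathrm{tp}(x/M)\mapsto F(o,x)$ and a Borel section. ∎

**Lemma 4.2.** Suppose that a sort $X$ of $\mathfrak C$ carries a $(\Lambda,S)$-tree structure. Let $\Gamma\le\mathrm{Aut}(\mathfrak C)$ act trivially on the other sorts, with $(X,\Gamma)$ rich. If $g\in\Gamma$ fixes a point of $X$, then for every finite tuple $a$ there is a model $M$ with $a\equiv_M ga$.

*Proof.* Let $m$ enumerate a model. For each finite subtuple $b$ of $m$, Lemma 3.4(b) gives $b'\equiv b$ with $a\equiv_{b'}ga$. By compactness, there is $m'\equiv m$ with $a\equiv_{m'}ga$. ∎

**Proposition 4.3.** If $G$ is profinite, the hypotheses of Lemma 4.1 hold in a one-sorted dp-minimal theory of cardinality at most $\mathrm{weight}(G)+\aleph_0$.

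*Proof.* We first describe one-point extensions of a finite $(\Lambda,S)$-tree $A$ with $|A|\ge2$. Suppose $b$ is attached to the edge with split $A_1|A_2$, and choose $a_i\in A_i$. The extension is obtained by two joins from $A_1\cup\{a_2\}$, the triangle $\{a_1,b,a_2\}$, and $A_2\cup\{a_1\}$. So it is determined by the edge and the triangle. Moreover, every triangle with the correct value of $f(a_1,a_2)$ occurs.

For an open normal subgroup $N$, let $X_N=X(G/N,KN/N)$. Use the finite relational language $\mathcal L_N$ consisting of the quartet relation and the relations "$f(x,y)\subseteq C$", where $C$ is a coset of an open normal subgroup containing $N$. By homogeneity, $X_N$ has quantifier elimination.

For $N'\le N$, we claim that the $\mathcal L_N$-reduct of $X_{N'}$ is isomorphic to $X_N$. It suffices to lift one-point extensions from $G/N$ to $G/N'$. This is trivial over at most one point. Otherwise, it suffices to lift a triangle, given a lift of $f(a_1,a_2)$. Choose any lift of $f(a_2,b)$ and any lift of the holonomy to $KN'/N'$. These determine the required lift of $f(b,a_1)$.

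Thus $T=\bigcup_N\mathrm{Th}(X_N)$ is complete and has quantifier elimination. Over $n\ge2$ points there are at most $n+(2n-3)|G/N|^2$ one-variable $\mathcal L_N$-types. An ICT pattern of depth two would give $n^2$ such types over $O(n)$ points, for a fixed $N$. So $T$ is dp-minimal.

In the monster model $X$, the labels modulo all $N$ define a function $F\colon X^2\to G$. Preimages of closed sets are $\emptyset$-type-definable. Since $K$ is closed, $X$ is a $(G,K)$-tree. Saturation and quantifier elimination show that $(X,\mathrm{Aut}(X))$ is rich.

By Lemma 4.2, an automorphism with a fixed point moves every finite tuple by Lascar distance at most $2$. The same then holds for an enumeration of a model, so the automorphism is Lascar strong. Lemma 3.4(a) now gives (3). ∎

## 5. A generic group of labels

Let $\Lambda$ be the free group on generators $x_0,x_1,\dots,s_0,s_1,\dots$. Let $S$ consist of $1$ and all conjugates of the $s_i^{\pm1}$. Let $\Phi\le\mathrm{Aut}(\Lambda)$ be generated by:

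* the transpositions of two $x$-generators, and of two $s$-generators;
* the maps $x_i\mapsto x_i\gamma$ that fix the other generators, where $\gamma$ does not involve $x_i$.

The group $\Phi$ is countable and preserves $S$. Each of its elements fixes all but finitely many generators. A *permutation* will mean a product of the transpositions above.

Let $\Omega=G^{\mathbb N}\times K^{\mathbb N}$, viewed as the space of homomorphisms $\rho\colon\Lambda\to G$ with $\rho(s_i)\in K$ for all $i$. Then $\rho(S)\subseteq K$. The space $\Omega$ is compact, hence Baire. Each $\alpha\in\Phi$ gives a homeomorphism $\rho\mapsto\rho\alpha$.

Let $\mathbb M$ be any countable structure, in a countable language, such that:

* $(\Lambda,\cdot,S)$ is one of its sorts;
* every $\alpha\in\Phi$ extends to an automorphism of $\mathbb M$;
* every $\Phi$-orbit in every $\Lambda^k$ is $\emptyset$-definable.

Fix a base $\mathcal B$ of $G$ of least cardinality. For $\rho\in\Omega$, let $\mathbb M_\rho$ be the expansion of $\mathbb M$ by the predicates $P_U=\rho^{-1}(U)$, for $U\in\mathcal B$.

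Put $\|\varphi(a)\|=\{\rho:\mathbb M_\rho\models\varphi(a)\}$. Since $\mathbb M$ is countable, this set is Borel, and so has the Baire property. For $a$ in $\Lambda$ and $\alpha\in\Phi$,

$$\mathbb M_{\rho\alpha}\models\varphi(a)\iff \mathbb M_\rho\models\varphi(\alpha a).\tag{4}$$

A *box on* a finite set $I$ of generators is a nonempty set of the form $\{\rho:\rho(z)\in U_z\text{ for }z\in I\}$, with $U_z\in\mathcal B$. A box $W$ *forces* $\varphi(a)$ if $W\setminus\|\varphi(a)\|$ is meagre. In that case, by (4), comeagre many $\rho$ satisfy:

$$\text{for all }\alpha\in\Phi,\quad \rho\alpha\in W\ \Longrightarrow\ \mathbb M_\rho\models\varphi(\alpha a).\tag{5}$$

We also use the following observation. Given infinitely many boxes on pairwise disjoint sets of generators, comeagre many $\rho$ lie in infinitely many of them.

**Lemma 5.1.** Let $a$ be a tuple from the subgroup $\langle I\rangle$, and let $W$ be a box on $I$. If $W\cap\|\varphi(a)\|$ is nonmeagre, then some box $W'\subseteq W$ on $I$ forces $\varphi(a)$.

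*Proof.* By the Baire property, $\varphi(a)$ is forced by $W'\cap W''$, where $W'\subseteq W$ is a box on $I$ and $W''$ is a box on a set disjoint from $I$. Apply permutations fixing $I$. By (4), we can replace $W''$ by each of infinitely many copies on pairwise disjoint sets. Their union is comeagre, so $W'$ forces $\varphi(a)$. ∎

Taking $I=\emptyset$ shows that each sentence holds either for meagre many or for comeagre many $\rho$. The sentences of the second kind form a complete consistent theory $T(\mathbb M)$. Its cardinality is at most $\mathrm{weight}(G)+\aleph_0$. Stars will denote interpretations in its monster model.

For $\lambda\in\Lambda^*$, there is a unique $\mathrm{st}(\lambda)\in G$ such that $P_U(\lambda)$ holds for every basic neighbourhood $U$ of $\mathrm{st}(\lambda)$. Existence holds because $G$ is compact and a finite basic cover of $G$ gives a cover of $\Lambda$ in every $\mathbb M_\rho$. Uniqueness holds because disjoint sets $U$ give disjoint predicates. This map has three further properties.

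* The preimage of a closed set $C$ is defined by the formulas $\neg P_U$ with $\overline U\cap C=\emptyset$.
* It is a homomorphism, since $UV\subseteq W$ implies $P_UP_V\subseteq P_W$.
* We have $\mathrm{st}(\Lambda^*)=G$ and $\mathrm{st}(S^*)=K$. Indeed, $\rho(S)\subseteq K$ always holds. For a given nonempty open subset of $G$ (respectively $K$), comeagre many $\rho$ send some $x_i$ (respectively $s_i$) into it. Now use saturation.

In particular,

$$\mathrm{st}^{-1}(H)=\ker(\mathrm{st})\cdot\langle S^*\rangle.\tag{6}$$

The next proposition says that the labels contribute nothing beyond $G$.

**Proposition 5.2.** The following hold in $T(\mathbb M)$.

(a) If $u\equiv v$ are finite tuples from $\Lambda^*$, then $d_L(u,v)\le4$.

(b) Every $\gamma\in\ker(\mathrm{st})$ has the form $u^{-1}v$, with $u\equiv v$ in $\Lambda^*$.

*Proof.* (a) Let $\theta$ be a thick formula on $\Lambda^k$, with bound $n$. Regard it as a graph.

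*Claim. Every nonempty $\emptyset$-definable set $\psi\subseteq(\Lambda^*)^k$ contains a nonempty $\emptyset$-definable set in which any two points have a common $\theta$-neighbour.*

Some $\|\psi(a)\|$ is nonmeagre. So some box $W$ on a set $I$, with $a$ in $\langle I\rangle$, forces $\psi(a)$. Using permutations, take $n$ copies $(I_j,a_j,W_j)$ of $(I,a,W)$, with the $I_j$ pairwise disjoint. Then $W_j$ forces $\psi(a_j)$, and $\bigcap_jW_j$ is nonempty and open.

By thickness, some $\|\theta(a_i,a_j)\|$ with $i\ne j$ is nonmeagre in $W_i\cap W_j$. Renumber so that $i=1$ and $j=2$. By Lemma 5.1, there are boxes $W'_1\subseteq W_1$ on $I_1$ and $W'_2\subseteq W_2$ on $I_2$ such that $W_1'\cap W_2'$ forces $\theta(a_1,a_2)$.

There is a formula $\psi'$ that defines, in every $\mathbb M_\rho$, the set

$$\{\alpha a_1:\alpha\in\Phi,\ \rho\alpha\in W'_1\}.$$

Namely, $\psi'(y)$ says that there is $\bar z$ such that $(\bar z,y)$ lies in the $\Phi$-orbit of $(I_1,a_1)$ and $\bar z$ satisfies the predicates specifying $W'_1$. For comeagre many $\rho$, this set is nonempty and, by (5), contained in $\psi$.

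For comeagre many $\rho$ the following argument also applies. Let $\rho\alpha,\rho\beta\in W'_1$. By the observation before Lemma 5.1, there is a permutation $\pi$ fixing $I_1$ pointwise such that $\rho\pi\in W'_2$ and both $\alpha$ and $\beta$ fix $\pi I_2$ pointwise. Then $\rho\alpha\pi$ and $\rho\beta\pi$ lie in $W'_1\cap W'_2$. By (5), $\theta(\alpha a_1,\pi a_2)$ and $\theta(\beta a_1,\pi a_2)$ hold.

The properties just established for $\psi'$ are first-order, so they hold in $T(\mathbb M)$. This proves the claim.

Now choose sets $\psi_1,\psi_2,\dots$ as in the claim, each disjoint from the $\theta$-neighbourhoods of the earlier ones. By thickness, fewer than $n$ sets can be chosen. When the process stops, the $\theta$-neighbourhoods of the $\psi_i$ cover $(\Lambda^*)^k$. They are $\emptyset$-definable, so $u$ and $v$ lie in a common one. Hence $u$ and $v$ have $\theta$-distance at most $4$. Compactness, applied to all thick $\theta$, gives (a).

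(b) This is a form of Pettis's argument. Let $\psi_1,\dots,\psi_l$ be a $\emptyset$-definable partition of $\Lambda^*$. By Lemma 5.1, some box $\{\rho:\rho(x_0)\in V\}$ forces some $\psi_j(x_0)$. Choose a nonempty open $V'$ and a basic neighbourhood $U$ of $1$ with $V'U\subseteq V$.

For comeagre many $\rho$, infinitely many $\rho(x_i)$ lie in $V'$. Given $\gamma\in\rho^{-1}(U)$, choose such an $x_i$ that does not occur in $\gamma$. Both $x_i$ and $x_i\gamma$ lie in $\Phi x_0$, and $\rho$ sends both into $V$. By (5), both satisfy $\psi_j$. So $T(\mathbb M)$ contains the sentence

$$\forall\gamma\,\big(P_U(\gamma)\to\exists u\,(\psi_j(u)\wedge\psi_j(u\gamma))\big).$$

If $\mathrm{st}(\gamma)=1$, compactness over all partitions gives $u$ with $u\equiv u\gamma$. ∎

## 6. Realization for arbitrary compact groups

Keep $\Lambda,S,\Phi$ from Section 5, and put $X=X(\Lambda,S)$. Let $\mathbb M$ be the two-sorted structure $(\Lambda,X)$. Its language has the group operation, $S$, predicates for the $\Phi$-orbits, the quartet relation, and $f\colon X^2\to\Lambda$.

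For $\alpha\in\Phi$, replacing $f$ by $\alpha\circ f$ gives another Fraïssé limit of the same class. By uniqueness of the limit, $\alpha$ extends to an automorphism $\tilde\alpha$ of $\mathbb M$. So Section 5 applies to $\mathbb M$.

Each $\tilde\alpha$ normalizes $\mathrm{Aut}(X)$. By Löwenheim–Skolem, there is a countable $\Gamma\le\mathrm{Aut}(X)$, normalized by all the $\tilde\alpha$, such that

$$\mathbb M^+:=(\Lambda,X,\Gamma)\preceq(\Lambda,X,\mathrm{Aut}(X)).$$

Here the third sort carries its group operation and its action on $X$. Section 5 applies to $\mathbb M^+$ as well.

Put $T=T(\mathbb M)$ and $T^+=T(\mathbb M^+)$. Then $T$ is a reduct of $T^+$. Choose a monster model $(\Lambda^*,X^*,\Gamma^*)$ of $T^+$ whose reduct $\mathfrak C=(\Lambda^*,X^*)$ is a monster model of $T$; a suitable special model will do.

The pair $(X^*,\Gamma^*)$ is rich for $(\Lambda^*,S^*)$. The group $\Gamma^*$ acts by automorphisms of $\mathfrak C$ that fix $\Lambda^*$ pointwise. Put $F=\mathrm{st}\circ f$.

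**Proposition 6.1.** The theory $T$ and the function $F$ satisfy the hypotheses of Lemma 4.1.

*Proof.* Only (3) needs proof. Fix $o\in X^*$. Since $\Gamma^*$ is transitive on $X^*$ and trivial on $\Lambda^*$, tuples from $\Lambda^*$ satisfy

$$u\equiv v\ \Longrightarrow\ u\equiv_o v.\tag{7}$$

*Step 1: every $\sigma\in\mathrm{Aut}(\mathfrak C)$ that fixes $o$ is Lascar strong.*

Let $a$ be a finite tuple containing $o$. Let $u$ list the entries of $a$ in $\Lambda^*$, together with the values of $f$ on pairs of its entries in $X^*$. By Proposition 5.2(a), $d_L(u,\sigma u)\le4$. By (7), the indiscernible sequences witnessing this are indiscernible over $o$. So $\sigma u=\tau u$, where $\tau$ is a product of four automorphisms that each fix a model containing $o$.

The map $\tau a\mapsto\sigma a$ is the identity on the entries in $\Lambda^*$. On the entries in $X^*$, it is an isomorphism of $(\Lambda^*,S^*)$-trees that fixes $o$. By richness, it is induced by an element of $\Gamma^*$ fixing $o$. Lemma 4.2 gives $d_L(\tau a,\sigma a)\le2$, so $d_L(a,\sigma a)\le10$.

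This bound does not depend on $a$. It therefore holds for an enumeration of a model, and $\sigma$ is Lascar strong. Note that $o$ was arbitrary.

*Step 2: proof of (3).*

By Step 1 and Lemma 3.4(a), there is a homomorphism $\kappa\colon\Lambda^*\to\mathrm{Gal}(T)$ that kills $S^*$ and satisfies $\kappa(f(o,go))=[g]$ for $g\in\Gamma^*$. Every $\sigma\in\mathrm{Aut}(\mathfrak C)$ agrees at $o$ with some $g\in\Gamma^*$. By Step 1 again,

$$[\sigma]=\kappa(f(o,\sigma o)).\tag{8}$$

Suppose that $u\equiv v$ in $\Lambda^*$. By (7), some automorphism $\tau$ fixes $o$ and sends $u$ to $v$. Choose $g\in\Gamma^*$ with $f(o,go)=u$. Then $f(o,\tau go)=v$, so

$$\kappa(v)=[\tau g]=[g]=\kappa(u).$$

By Proposition 5.2(b), $\kappa$ kills $\ker(\mathrm{st})$. By (6), it kills $\mathrm{st}^{-1}(H)$. Now (8) gives (3). ∎

Propositions 4.3 and 6.1, with Lemmas 2.1 and 4.1, prove all the realization statements in Theorems A and C.

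**Proof of Theorem B.** Work in $T^+$. Let $N=(\Gamma^*)^{000}_\emptyset$ be the smallest invariant subgroup of bounded index. It is normal.

We first show that $N$ contains every $g\in\Gamma^*$ with a fixed point. By Lemma 3.5 and elementarity, the following holds for each $n$. The element $g$ is a product of six elements $k$, each admitting $t_1,\dots,t_n$ such that $k$ has the form $[h,t_i^{-1}t_j]$ whenever $i<j$. By saturation, the same holds with sequences $(t_i)$ whose length is a cardinal greater than the index of $N$. Two of the $t_i$ then lie in the same coset of $N$. So each $k$ lies in $N$, and $g\in N$.

Consider the epimorphism $\pi\colon\Gamma^*\to G/H$ given by $\pi(g)=F(o,go)H$. By Lemma 3.4(a), its kernel does not depend on $o$, so it is invariant. It has bounded index, and hence contains $N$.

Conversely, $N$ contains the kernel of $\Gamma^*\to\Lambda^*/\langle S^*\rangle$. So it corresponds to a normal subgroup $N'\supseteq\langle S^*\rangle$ of bounded index in $\Lambda^*$. This subgroup does not depend on $o$, so it is invariant. Thus $u\equiv_Lv$ implies $u^{-1}v\in N'$. Proposition 5.2, applied to $\mathbb M^+$, gives $\ker(\mathrm{st})\subseteq N'$. By (6), $\ker\pi\subseteq N$.

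Hence $\Gamma^*/N\cong G/H$. For a model $M\ni o$, this isomorphism is induced by the continuous surjection $\mathrm{tp}(g/M)\mapsto F(o,go)$ onto $G$. It is therefore a homeomorphism for the logic topology. ∎

## 7. Completion of Theorems A and C

We use the following results of [KPR, §2 and Lemma 3.1] and [KR, Fact 4.7, Corollary 6.12, Proposition 7.2, Corollary 7.9].

**Fact 7.1.** Every complete theory has a model $M$, enumerated by $m$, with the properties below. Let $EL$ be the Ellis semigroup of the flow $(\mathrm{Aut}(M),S_m(M))$, and put $R(\eta)=\eta(\mathrm{tp}(m/M))$. Let $u$ be an idempotent in a minimal left ideal, and let $\mathcal G$ be the group $u\,EL\,u$. Write $\overline{\mathcal G}$ for its closure in $EL$.

1. The map $R\colon EL\to S_m(M)$ is a continuous surjection. For $\eta,\eta'\in EL$, there are $\sigma,\sigma'\in\mathrm{Aut}(\mathfrak C)$ such that $\sigma m$, $\sigma'm$ and $\sigma\sigma'm$ realize $R(\eta)$, $R(\eta')$ and $R(\eta\eta')$, respectively.
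2. There are a compact group $G$, a continuous map $q\colon\overline{\mathcal G}\to G$ that restricts to an epimorphism on $\mathcal G$, and a topological quotient epimorphism $r\colon G\to\mathrm{Gal}(T)$, such that $r(q(\eta))=[R(\eta)]$ for all $\eta\in\overline{\mathcal G}$.

If $T$ is countable, $M$ can be taken countable and $G$ Polish.

(In general, $M$ is itself a monster model and $\mathfrak C$ is a larger one. The second assertion of part 1 is a compactness argument that works for any $M$.)

Put $H=\ker r$. The next proposition finishes Theorem A(1); compare the compact error set of [Hr]. The necessity in A(2) is the theorem of [KR].

**Proposition 7.2.** The subgroup $H$ is compactly generated.

*Proof.* Let $|\sigma|\in\mathbb N\cup\{\infty\}$ be the word length of $\sigma$ with respect to the automorphisms that fix some model. Then $d(\sigma,\tau)=|\sigma^{-1}\tau|$ is bi-invariant. Also, $\sigma m\equiv_M\tau m$ implies $d(\sigma,\tau)\le2$.

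For $\eta\in EL$, choose $\sigma_\eta$ with $\sigma_\eta m\models R(\eta)$. Fact 7.1(1) gives $d(\sigma_{\eta\eta'},\sigma_\eta\sigma_{\eta'})\le6$. It follows that $|\sigma_u|\le6$ and $d(\sigma_{u\eta u},\sigma_\eta)\le24$.

Let $B=\{\delta\in\mathcal G:|\sigma_\delta|\le59\}$. Then $R(B)$ lies in the closed set $\{\mathrm{tp}(m'/M):d_L(m,m')\le118\}$. So $q(\overline B)$ is a compact subset of $H$. We show that it generates $H$.

Let $\eta\in\mathcal G$ with $q(\eta)\in H$. There is a chain $\mathrm{id}=\tau_0,\dots,\tau_n=\sigma_\eta$, with $n\geq1$ and $d(\tau_i,\tau_{i+1})\le1$. Choose $\eta_i\in EL$ with $R(\eta_i)=\mathrm{tp}(\tau_im/M)$, taking $\eta_0=\mathrm{id}$ and $\eta_n=\eta$.

Put $\zeta_i=u\eta_iu$ and $\delta_i=\zeta_i^{-1}\zeta_{i+1}$, computed in $\mathcal G$. Then $d(\sigma_{\zeta_i},\tau_i)\le26$, so $|\sigma_{\delta_i}|\le26+1+26+6=59$. Thus $\eta=\delta_0\cdots\delta_{n-1}$ is a product of elements of $B$. ∎

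**Proposition 7.3.** Let $T$ be countable, and let $m'$ enumerate any countable model $M'$. There are Borel maps $S_{m'}(M')\to G$ and $G\to S_{m'}(M')$ that commute with the projections to $\mathrm{Gal}(T)$.

*Proof.* First take $M'=M$. The set

$$Z=\{(p,g)\in S_m(M)\times G:[p]=r(g)\}$$

is the image under $\mathrm{id}\times q$ of $\{(p,\eta)\in S_m(M)\times\overline{\mathcal G}:p\equiv_LR(\eta)\}$. Since $\equiv_L$ is $F_\sigma$, we can write $Z=\bigcup_nZ_n$ with $Z_n$ compact. Both projections of $Z$ are onto.

Fix one of the two projections. Its restriction to each $Z_n$ has a Borel section over its compact image. At each point, use the section with the least available $n$. This gives a Borel section of the projection. The two sections yield the required maps.

For general $M'$, pass through a countable model containing both $M$ and $M'$. Use the restriction maps between type spaces and their Borel sections. ∎

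**Proof of Theorem C.** For (1), choose $M'$ containing $a$. Combine Proposition 7.3 with the restriction map $S_{m'}(M')\to S_a(M')$ and a Borel section of it. We get Borel maps in both directions between $S_a(M')$ and $G$. Whenever $p$ and $g$ correspond under either map, the $E$-class of $p$ is $r(g)[a]_E$. So both maps are reductions, and $E\sim_B G/L$.

Proposition 7.3 also gives $\mathrm{Gal}(T)\sim_BG/H$ and, by restriction, $\mathrm{Gal}_0(T)\sim_B\overline H/H$. Together with the realization results, this proves (2). Part (3) was proved in Sections 4 and 6. ∎

## 8. Proof of Theorem D

We use four known results. We abbreviate "locally compact second countable" to lcsc.

* **(F1)** [Mac, Theorem 7.1] A standard Borel group with a nonzero finite left quasi-invariant measure has an lcsc group topology with the same Borel sets.
* **(F2)** [GM, Theorem 3.20] If a compactly generated locally compact group has relatively compact conjugacy classes, then its commutator subgroup has compact closure.
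* **(F3)** [Ke1] A Borel right action of an lcsc group on a standard Borel space has a Borel set $D$ meeting every orbit, and a neighbourhood $V$ of $1$, such that $yV\cap D=\{y\}$ for all $y\in D$.
* **(F4)** An increasing countable union of Borel graphs of polynomial growth has hyperfinite connectedness relation. Indeed, each such graph has finite Borel asymptotic dimension [BY], and increasing unions of locally finite Borel graphs with this property are hyperfinite [CJMST, Theorem 1.10].

Let $a\in Y$, and let $G,r,H$ be as in Section 7. Let $L$ and $G_Y$ be the preimages in $G$ of the stabilizers of $[a]_{\equiv_L}$ and of $Y$, respectively. Then $H\le L\le G_Y$.

The group $G_Y$ is closed, since the space of Kim–Pillay classes is Hausdorff. The Borel maps in the proof of Theorem C show that $L$ is Borel, and that $\equiv_L$ on $Y$ is Borel bireducible with $G_Y/L$. Assume that $\varphi$ is a Borel reduction of $G_Y/L$ to a countable Borel equivalence relation.

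**Step 1: $L$ has an lcsc group topology with the same Borel sets.**

This follows the idea of Feldman and Ramsay [FR]. By Feldman–Moore, the target relation is induced by a Borel action of a countable group $\{\gamma_n\}$. By Jankov–von Neumann, $\varphi$ has a $\sigma(\Sigma^1_1)$-measurable section $t$ over its range. Let $D_0$ be the range of $t$.

Put $e_n(g)=t(\gamma_n\varphi(g))$ when this is defined, and $e_n(g)=t(\varphi(g))$ otherwise. These measurable functions enumerate $D_0\cap gL$. Let $\mu$ be Haar measure on $G_Y$. For Borel $B\subseteq L$, put

$$\nu(B)=\sum_n2^{-n}\mu\{g:g^{-1}e_n(g)\in B\}.$$

Then $\nu(B)=0$ if and only if $gB\cap D_0=\emptyset$ for almost every $g$. Since $\mu$ is right invariant, $\nu$ is left quasi-invariant. Now apply (F1).

From now on, $L$ carries this topology. The inclusion $L\to G$ is a Borel homomorphism of Polish groups, so it is continuous.

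**Step 2: the closure $H'$ of $H$ in $L$ is cocompact.**

Let $T_a$ be $T$ with constants for $a$. The image of the natural homomorphism $\mathrm{Gal}(T_a)\to\mathrm{Gal}(T)$ is the stabilizer of $[a]_{\equiv_L}$, which is $L/H$.

Let $G_a$ be the compact Polish cover of $\mathrm{Gal}(T_a)$. Apply Proposition 7.3 to both theories, over a model containing $a$. This lifts the epimorphism $G_a\to L/H$ to a Borel map $G_a\to L$. The resulting epimorphism $G_a\to L/H'$ is Borel, hence continuous. So $L/H'$ is compact.

**Step 3: each $h\in H$ has a relatively compact conjugacy class in $L$.**

Write $L=\bigcup_kC_k$ with $C_k$ compact, and let $\overline L$ be the closure of $L$ in $G$. Since $H$ is normal in $G$, the closed sets $\{g\in\overline L:ghg^{-1}\in C_k\}$ cover $\overline L$. By Baire's theorem, one of them contains a nonempty open set $O$. By density and compactness, finitely many translates $l_iO$, with $l_i\in L$, cover $\overline L$. So the conjugacy class of $h$ lies in $\bigcup_il_iC_kl_i^{-1}$.

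**Step 4: $L$ has polynomial growth.**

By Step 2, every compact subset of $L$ lies in a symmetric, open, relatively compact set $Q\ni1$ with $QH'=L$. Since $Q$ is open, $QH=L$. So $Q^2\subseteq QP$ for some finite $P\subseteq H$. By induction, $Q^n\subseteq QP^{n-1}$.

Let $L_1$ be the closure of $\langle P\rangle$ in $L$. Let $W$ be a compact symmetric neighbourhood of $1$ in $L_1$ that contains $P$. Then $W$ generates $L_1$.

The topologies of $L$ and $G$ agree on the compact set $W^3$. So there is a conjugation-invariant neighbourhood $U$ of $1$ in $G$ with $U\cap W^3\subseteq W$. The set $V_1=U\cap W=U\cap W^3$ is invariant under conjugation by $W$, and hence by $L_1$. It is a relatively compact neighbourhood of $1$ in $L_1$, so $L_1=\langle P\rangle V_1$. With Step 3, this shows that every conjugacy class of $L_1$ is relatively compact.

By (F2), $L_1$ is abelian modulo a compact normal subgroup $C$. Thus $P^{n-1}$ meets at most $n^{|P|}$ cosets of $C$, and $Q^n$ is covered by $n^{|P|}$ right translates of $QC$. So the right Haar measure of $Q^n$ is $O(n^{|P|})$. Since $Q^n$ is symmetric, the same holds for left Haar measure $\lambda$.

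**Step 5: conclusion.**

Apply (F3) to the right action of $L$ on $G_Y$, obtaining $D$. Choose sets $Q_0\subseteq Q_1\subseteq\cdots$ as in Step 4 whose union is $L$. Choose an open neighbourhood $V_0\subseteq Q_0$ of $1$ such that the sets $yV_0$, for $y\in D$, are pairwise disjoint.

For each $k$, define a Borel graph on $D$ by joining distinct $y,y'$ when $y^{-1}y'\in Q_k$. As $y'$ ranges over the ball of radius $n$ about $y$, the sets $y^{-1}y'V_0$ are disjoint subsets of $Q_k^{n+1}$. So the ball has at most $\lambda(Q_k^{n+1})/\lambda(V_0)$ points. By Step 4, each graph has polynomial growth.

These graphs increase with $k$, and the connectedness relation of their union is the coset relation on $D$. By (F4), that relation is hyperfinite, hence Borel reducible to $E_0$ [DJK]. The set $D$ meets each coset in a nonempty countable set. By Lusin–Novikov, $G_Y/L$ is Borel reducible to its restriction to $D$. This proves Theorem D. ∎
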